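\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Kronecker's theorem and Sidon sets]{Selberg's box inequality for lattices, Kronecker's theorem and Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

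\begin{abstract}
We prove that Selberg's lower bound for the number of lattice points in an interval extends to boxes in $\R^d$ in product form, with a constant independent of $d$. This removes the dependence on the dimension from the quantitative form of Kronecker's theorem. The same method shows that every Sidon set in a torsion-free abelian group is a finite union of interpolation sets for almost periodic functions. In particular, no Sidon set of integers is dense in the Bohr compactification of $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the passage from a spectral gap to a pointwise conclusion, when the number of variables is large. Write $e(t)=e^{2\pi it}$, and let $\|t\|$ be the distance from $t$ to $\Z$. For a lattice $\Gamma\subset\R^d$ let
\[
\Gamma^*=\{w\in\R^d:\ w\cdot\gamma\in\Z\ \text{ for all }\gamma\in\Gamma\}.
\]
Suppose that $\Gamma^*$ has no nonzero point in a given box centered at the origin. How large must a box be in order to contain a point of $\Gamma$?

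\smallskip

In one variable, questions of this type are settled by the extremal functions of exponential type that Beurling introduced for almost periodic functions and Selberg for the large sieve \cite{S,V}. That theory now covers large classes of even, odd and truncated functions; see Carneiro and Littmann \cite{CL} and the works cited there. Its Diophantine applications, however, often involve many variables \cite{BMV,HV}, and here the two sides behave differently. A product of Selberg majorants majorizes a box, but a product of minorants does not minorize it. Selberg's substitute for the cube $[-1,1]^d$, with spectrum in $[-\delta,\delta]^d$, requires $\delta>d-\frac12$. Carruth, Elkies, Gon\c{c}alves and Kelly \cite{CEGK} showed that for $\delta=1$ and $d>717$ no minorant has positive integral.

\smallskip

A loss with the dimension also appears in the quantitative forms of Kronecker's theorem, from Tur\'an \cite{T} to Gonek and Montgomery \cite{GM}; see also \cite{M}. To solve $N$ inequalities $\|\lambda_jt-\alpha_j\|\le\epsilon_j$, the theorem of \cite{GM} excludes linear relations among the $\lambda_j$ with coefficients up to about $\epsilon_j^{-1}\log(N/\epsilon_j)$. Banaszczyk's Gaussian method \cite{B} also loses a logarithm of the dimension. The covering radius of general convex bodies has recently been studied in \cite{LRR}, and the subspace flatness conjecture is proved in \cite{F}. The latter has a factor $\log d$, which is necessary for general bodies.

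\smallskip

Any loss with the dimension is fatal when there are infinitely many frequencies. This is the situation in two old problems on Sidon sets: is every Sidon set a finite union of interpolation sets for almost periodic functions, and can a Sidon set be dense in the Bohr compactification? Both are discussed at length by Graham and Hare \cite{GH}. It is known that every finite subset of a Sidon set has a subset of proportional size with uniform interpolation properties \cite{GH,R}. Iterating this splits $n$ elements into $O(\log n)$ classes. To our knowledge both problems have remained open, even for $\Z$.

\smallskip

Our aim is to remove these logarithms. We prove the lattice point inequality that a product of minorants would have given, up to an absolute constant in each factor. We deduce a form of Kronecker's theorem that is independent of the dimension, and we solve both problems on Sidon sets in torsion-free groups. We do not construct a minorant. Instead we study an extremal problem for the orders of vanishing of exponential sums with spectrum in a box.

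\smallskip

Several of our tools are borrowed. Functionals like the one in Section \ref{sec:ext} occur in K-stability \cite{HL}, and the convexity argument for uniqueness follows Xu and Zhuang \cite{XZ}. Shrinking a singular center to a point and then solving a $\bar\partial$-equation is the standard approach to Fujita's freeness conjecture \cite{AS}. The recent work on that conjecture \cite{H,O} suggested the use of a minimizing valuation here, and we claim no priority for this general scheme. The new ingredients are the fixed point argument of Section \ref{sec:main}, which lets all the steps of an induction on the dimension share one cube, and the determinant estimate of Section \ref{sec:sidon}.

\section{Results}

\subsection{Lattice points in boxes} For a discrete subgroup $M\subset\R^d$, let $\det M$ be its Euclidean covolume in its linear span, with $\det\{0\}=1$. All our results rest on the following criterion. Cubes and boxes are closed and parallel to the axes, unless stated otherwise.

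\begin{theorem}[Determinant criterion]\label{thm:det}
Let $\Lambda\subset\R^d$ be a discrete subgroup such that $\det M\ge1$ for every subgroup $M\subset\Lambda$. Then every cube of side $3000$ contains a point $y$ with $w\cdot y\in\Z$ for all $w\in\Lambda$.
\end{theorem}

\begin{theorem}[Selberg's inequality for boxes]\label{thm:box}
Let $\Gamma\subset\R^d$ be a lattice such that $\Gamma^*$ has no nonzero point in $\prod_i(-\delta_i,\delta_i)$. Every box $I$ with sides $L_1,\dots,L_d$ satisfies
\begin{equation}\label{eq:box}
\prod_{i=1}^d\Big(L_i-\frac{3000}{\delta_i}\Big)_+\le\ \det\Gamma\cdot|\Gamma\cap I|\ \le\prod_{i=1}^d\Big(L_i+\frac1{\delta_i}\Big).
\end{equation}
\end{theorem}

\noindent{\it Remark 1.} The upper bound is classical. By folding $I$ onto $\R^d/\Gamma$, we see that the two products also bound
\[
\int_I\Big|\sum_{w\in\Gamma^*}c_w\,e(w\cdot y)\Big|^2\,{\rm d}y
\]
from below and above whenever $\sum|c_w|^2=1$. Our proof uses the group structure, and does not treat arbitrary separated frequencies. We have not tried to optimize the constant $3000$.

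\subsection{Kronecker's theorem}

\begin{theorem}[Dimension-free Kronecker theorem]\label{thm:kron}
Let $\lambda_1,\dots,\lambda_N\in\R$, let $\epsilon_1,\dots,\epsilon_N\in(0,\frac12]$ and let $\delta>0$. Assume that
\[
|m_1\lambda_1+\dots+m_N\lambda_N|\ge\delta
\]
for all nonzero $m\in\Z^N$ with $|m_j|<1500/\epsilon_j$ for every $j$. Then, for any real $\alpha_1,\dots,\alpha_N$, every closed interval of length $3000/\delta$ contains a number $t$ such that
\[
\|\lambda_jt-\alpha_j\|\le\epsilon_j\qquad(1\le j\le N).
\]
\end{theorem}

\noindent{\it Remark 2.} The order $1/\epsilon_j$ is best possible. If $\lambda_2=q\lambda_1$ with $q$ a positive integer, the targets $\alpha_1=0$, $\alpha_2=\frac12$ cannot be reached when $q\epsilon_1+\epsilon_2<\frac12$.

\subsection{Sidon sets} Let $G$ be a discrete abelian group, and let $\widehat G$ be the compact group of homomorphisms $G\to\R/\Z$. A set $E\subset G$ is a \emph{Sidon set} if there is a constant $\kappa$ such that
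\[
\sum_{g\in E}|c_g|\le\kappa\,\sup_{\xi\in\widehat G}\Big|\sum_{g\in E}c_g\,e(\xi(g))\Big|
\]
for all finitely supported $(c_g)$. A set is \emph{quasi-independent} if it satisfies no nontrivial relation with coefficients in $\{-1,0,1\}$. Pisier \cite{P} proved that $E$ is a Sidon set if and only if there is $\delta\in(0,1]$ such that
\begin{equation}\label{eq:pisier}
\begin{gathered}
\text{every finite }U\subset E\setminus\{0\}\text{ has a quasi-independent subset}\\
\text{with at least }\delta|U|\text{ elements.}
\end{gathered}
\end{equation}

We call $E$ an \emph{$\epsilon$-Kronecker set} if for every $\phi:E\to\R/\Z$ there is $\xi\in\widehat G$ with $\|\xi(g)-\phi(g)\|\le\epsilon$ for all $g\in E$. It is an \emph{$I_0$ set} if every bounded function on $E$ extends to an almost periodic function on $G$.

\begin{theorem}[Decomposition of Sidon sets]\label{thm:sidon}
Let $G$ be torsion-free and let $E\subset G$ be a Sidon set, with $\delta$ as in \eqref{eq:pisier}. Let $0<\epsilon\le\frac12$ and put $L=1500/\epsilon$. Then $E\setminus\{0\}$ is the union of at most $\lceil16\,\delta^{-1}L\log L\rceil$ sets that are $\epsilon$-Kronecker.
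\end{theorem}

\begin{corollary}\label{cor:bohr}
Let $G\ne\{0\}$ be torsion-free and let $E\subset G$ be a Sidon set.

\smallskip
\noindent{\rm(i)} $E$ is a finite union of $I_0$ sets.

\smallskip
\noindent{\rm(ii)} No element of $G$ is a cluster point of $E$ in the Bohr topology. In particular, $E$ is not dense in the Bohr compactification of $G$.
\end{corollary}

Finite unions of $I_0$ sets are Sidon sets by Drury's theorem (see \cite{GH}), so (i) characterizes Sidon sets. We do not treat groups with torsion, or Pisier's question on decompositions into quasi-independent sets.

\subsection{Examples} A set of integers with distinct subset sums satisfies \eqref{eq:pisier} with $\delta=1$. Hence there is an absolute $r$ such that, for each such set, some real numbers $t_1,\dots,t_r$ satisfy $\max_s\|nt_s\|\ge\frac14$ for all of its elements $n$. If a set satisfies no nontrivial relation with integer coefficients of modulus less than $L$, no partition is needed. By Lemmas \ref{lem:vaaler} and \ref{lem:good} below, it is itself a $(1500/L)$-Kronecker set.

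\section{An extremal problem for exponential sums}\label{sec:ext}

\subsection{Preliminaries} Fix a lattice $\Gamma\subset\R^d$. The finite sums $\sum_{\gamma\in\Gamma}c_\gamma e(\gamma\cdot z)$ form the ring $\cO$ of regular functions on the algebraic torus $T=\C^d/\Gamma^*\simeq(\C^*)^d$. We write $T$ multiplicatively, with identity $\one$, and we write $x^\gamma$ for $e(\gamma\cdot z)$.

By a \emph{valuation} we always mean a quasi-monomial valuation centered on $T$, which is defined as follows. Let $\pi:Y\to T$ be a proper birational morphism with $Y$ smooth. Let $z_1,\dots,z_d$ be algebraic local coordinates at a point of $Y$, in which the Jacobian of $\pi$ is a unit times $\prod z_i^{q_i}$. For $\alpha\in[0,\infty)^d$ put
\[
v(f)=\min\{\alpha\cdot n:\ z^n\text{ occurs in }f\circ\pi\},\qquad A(v)=\sum_i\alpha_i(1+q_i),
\]
with $v(0)=\infty$. The log discrepancy $A(v)$ depends only on $v$. We allow the trivial valuation, given by $\alpha=0$. The \emph{center} of $v$ is the irreducible subvariety of $T$ whose ideal is $\{f:v(f)>0\}$. Let $\cV$ be the set of valuations whose center contains $\one$.

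For a nonzero ideal $\fa=(f_1,\dots,f_r)$ put $v(\fa)=\min v(f_i)$ and $|\fa|^2=\sum|f_i|^2$. We use the following known facts, in which ``integrable'' means integrable near $\one$. For the first three see \cite{JM} and \cite[Chapter 9]{L}.

\begin{enumerate}
\item[(V1)] Let $c_i\ge0$. If $\prod|\fa_i|^{-2c_i}$ is integrable, then $\sum c_iv(\fa_i)\le A(v)$ for all $v\in\cV$. Conversely, these inequalities imply that $\prod|\fa_i|^{-2tc_i}$ is integrable for $0\le t<1$.
\item[(V2)] Given nonzero $f_1,\dots,f_r\in\cO$, there are finitely many closed simplicial cones in $\cV$, coming from a log resolution, on which $A(v)$ and the $v(f_i)$ are linear. Every $v\in\cV$ can be replaced by a member of one of these cones without changing the $v(f_i)$ and without increasing $A(v)$.
\item[(V3)] For $v\in\cV$ and $f\ne0$ we have $v(f)\le A(v)\ord_\one f$.
\item[(V4)] The number $\sup\{c:|f|^{-2c}\text{ is integrable}\}$ is lower semicontinuous in $f$ under locally uniform convergence \cite{DK}.
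\item[(V5)] If $(\sum|f_i|^2)^{-t}$ is integrable, then $\prod|f_i|^{-2t_i}$ is integrable for some $t_i\ge0$ with $\sum t_i=t$. This follows from Takagi's summation formula for multiplier ideals, in the form \cite[Corollary 2]{JoM}.
\end{enumerate}

For a family $f=(f_1,\dots,f_r)$ of nonzero elements of $\cO$, let $\cP(f)$ be the set of $c\in[0,\infty)^r$ such that $\sum c_iv(f_i)\le A(v)$ for all $v\in\cV$.

\begin{lemma}\label{lem:dual}
Let $\lambda\in[0,\infty)^r$ and suppose that $\lambda\cdot c\le a$ for all $c\in\cP(f)$. Then there is $v\in\cV$ with $A(v)\le a$ and $v(f_i)\ge\lambda_i$ for all $i$.
\end{lemma}

\begin{proof}
Discard the indices with $\lambda_i=0$; if none remain, take $v$ trivial. By (V2), the set of pairs $(a,\lambda)$ for which the conclusion holds is closed. We may therefore assume that the $\lambda_i$ are rational and that $\lambda\cdot c\le a'<a$ on $\cP(f)$. Choose $N>0$ such that all $N/\lambda_i$ are integers, and let $\fa$ be generated by the $f_i^{N/\lambda_i}$.

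If the conclusion fails, then by homogeneity $(a/N)v(\fa)\le A(v)$ for all $v\in\cV$. By (V1), $|\fa|^{-2t}$ is integrable for some $t>a'/N$. Take $t_i$ from (V5) and put $c_i=t_iN/\lambda_i$. Then $c\in\cP(f)$ and $\lambda\cdot c=Nt>a'$, a contradiction.
\end{proof}

In particular, given $v,v'\in\cV$ and a finite family $f$, there is $v''\in\cV$ with
\begin{equation}\label{eq:sum}
A(v'')\le A(v)+A(v'),\qquad v''(f_i)\ge v(f_i)+v'(f_i)\quad\text{for all }i.
\end{equation}

For a finite nonempty $B\subset\Gamma$ let $V_B$ be the span of the $x^\gamma$ with $\gamma\in B$. Let $r_t(B,v)$ be the dimension of the image of $V_B$ in $\cO/\{f:v(f)>t\}$, and put
\[
\Phi(B,v)=\int_0^\infty e^{-t}\,r_t(B,v)\,{\rm d}t.
\]
Since the $x^\gamma$ are units, we have $1\le\Phi(B,v)\le|B|$, and
\begin{equation}\label{eq:cover}
\Phi(B,v)\le|X|\,\Phi(B',v)\qquad\text{if }B\subset X+B'\text{ with }X\subset\Gamma.
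\end{equation}
Every basis $(s_i)$ of $V_B$ has at least $r_t(B,v)$ elements with $v(s_i)\le t$. Hence
\begin{equation}\label{eq:basis}
\Phi(B,v)\le\sum_ie^{-v(s_i)}.
\end{equation}
Equality holds if the basis is \emph{adapted} to $v$, that is, if $v(\sum c_is_i)=\min\{v(s_i):c_i\ne0\}$. By linear algebra, an adapted basis can be chosen orthonormal for a given inner product, and any two valuations have a common adapted basis.

\subsection{Existence and uniqueness} We minimize over $\cV$ functionals of the form
\begin{equation}\label{eq:F}
\cF(v)=mA(v)+\sum_\tau c_\tau\theta_\tau\log\Phi(B_\tau,v/\theta_\tau).
\end{equation}
Here $m>0$, the sum is finite, $c_\tau\ge0$ and $\theta_\tau>0$. We always require a term $\tau=0$ with $c_0>0$ and $\theta_0=1$, and that $B_\tau\subset B_0$ for all $\tau$. The data $m,c_0,B_0$ are regarded as fixed.

The functional is invariant under the translations of $T$. Every valuation has a translate in $\cV$, so a minimizer in $\cV$ is a minimizer among all valuations.

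\begin{lemma}\label{lem:min}
The functional $\cF$ has a minimizer in $\cV$. Moreover, for all $C,\varepsilon>0$ there is $\eta>0$ with the following property. If two functionals $\cF,\cF'$ have minima at most $C$ and satisfy $|\cF-\cF'|\le\eta$, then any minimizers $v,v'\in\cV$ of $\cF,\cF'$ satisfy
\[
|v(f)-v'(f)|\le\varepsilon\qquad(0\ne f\in V_{B_0}).
\]
In particular, all minimizers of $\cF$ in $\cV$ agree on $V_{B_0}$.
\end{lemma}

\begin{proof}
We have $\cF(v)\ge mA(v)$, and $\ord_\one$ is bounded on $V_{B_0}\setminus\{0\}$. By (V3), a bound for $\cF(v)$ therefore bounds $A(v)$ and the values of $v$ on $V_{B_0}\setminus\{0\}$.

Let $v_n$ be a minimizing sequence. Choose an orthonormal basis of each $V_{B_\tau}$ adapted to $v_n$, and collect these bases in one family $s^{(n)}$. Passing to a subsequence, we may assume that $s^{(n)}\to s$, $v_n(s^{(n)}_i)\to\lambda_i$ and $A(v_n)\to a$. Let $c\in\cP(s)$ be rational and let $0<t<1$. By (V1) and (V4), applied to a product of powers of the $s_i$, we have $tc\in\cP(s^{(n)})$ for large $n$. Thus $t\lambda\cdot c\le a$. Approximating from below, we obtain $\lambda\cdot c\le a$ on all of $\cP(s)$. Lemma \ref{lem:dual} and \eqref{eq:basis} now give a minimizer.

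For the second assertion, note that $\cF(v')\le\cF(v)+2\eta$. Choose a basis of each $V_{B_\tau}$ adapted to both $v$ and $v'$, and apply \eqref{eq:sum} to $v/2$, $v'/2$ and all these bases. Let $\lambda_i,\lambda_i'$ be the values of $v,v'$ on the basis of $V_{B_0}$. By \eqref{eq:basis} and the Cauchy--Schwarz inequality,
\[
\cF(v)\le\cF(v'')\le\tfrac12\big(\cF(v)+\cF(v')\big)-c_0\Delta,
\]
where
\[
\Delta=\tfrac12\log\sum e^{-\lambda_i}+\tfrac12\log\sum e^{-\lambda'_i}-\log\sum e^{-(\lambda_i+\lambda_i')/2}\ge0.
\]
Hence $\Delta\le\eta/c_0$. The vectors $\lambda,\lambda'$ lie in a fixed compact set, and each has smallest entry $0$. For such vectors $\Delta$ vanishes only if $\lambda=\lambda'$. So $\max|\lambda_i-\lambda_i'|\le\varepsilon$ when $\eta$ is small.
\end{proof}

\subsection{Minimizers centered at a point}

\begin{lemma}\label{lem:point}
Suppose that a minimizer $v$ of $\cF$ has center $\{\one\}$. Then every translate of $Q=m^{-1}\sum_\tau c_\tau\conv B_\tau$ meets $\Gamma$.
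\end{lemma}

\begin{proof}
Let $(s_{\tau i})_i$ be a basis of $V_{B_\tau}$ adapted to $v$, and put
\[
\kappa_{\tau i}=\frac{c_\tau}{m}\,\frac{e^{-v(s_{\tau i})/\theta_\tau}}{\Phi(B_\tau,v/\theta_\tau)}.
\]
Given $w\in\cV$, apply \eqref{eq:sum} to $v$ and $\varepsilon w$. Use \eqref{eq:basis} and the minimality of $v$, and differentiate at $\varepsilon=0$. This gives the inequality below. The equality follows by differentiating $\cF(tv)$ at $t=1$:
\begin{equation}\label{eq:lc}
\sum\kappa_{\tau i}\,w(s_{\tau i})\le A(w),\qquad\sum\kappa_{\tau i}\,v(s_{\tau i})=A(v).
\end{equation}

For the rest of this proof, choose linear coordinates in which $\Gamma=\Z^d$, so that $T=(\C^*)^d\subset\C^d$. Put $y=(\log|x_l|)_l$ and choose $M$ with $M\min_lv(x_l-1)>A(v)$. For $\xi\in\R^d$ and $0<\varepsilon<1$ consider the plurisubharmonic function
\[
\varphi=(1-\varepsilon)\sum\kappa_{\tau i}\log|s_{\tau i}|^2+\varepsilon M\log|x-\one|^2+2\xi\cdot y+2\sum_ly_l
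\]
on $T$. By \eqref{eq:lc} and (V1), $e^{-\varphi}$ is not integrable near $\one$, but it is locally integrable on a punctured neighborhood of $\one$. Let $\chi$ be a smooth cutoff with compact support in the full neighborhood, equal to $1$ near $\one$. Then $\int|\bar\partial\chi|^2e^{-\varphi}<\infty$. Since $T$ is pseudoconvex, H\"ormander's theorem \cite[Theorem 4.2.6]{Ho} provides $u$ with
\[
\bar\partial u=\bar\partial\chi,\qquad\int_T|u|^2e^{-\varphi}(1+|x|^2)^{-\varepsilon}<\infty,
\]
the integral being with respect to Lebesgue measure. The function $u$ is holomorphic near $\one$, so $u(\one)=0$. Thus $F=\chi-u$ is holomorphic on $T$ and $F(\one)=1$.

Let $\Sigma$ be the convex hull of $0$ and the unit vectors, and let $h_\varepsilon$ be the support function of $Q_\varepsilon=\xi+(1-\varepsilon)Q+\varepsilon(M+1)\Sigma$. Then
\[
e^{\varphi}(1+|x|^2)^\varepsilon\le Ce^{2h_\varepsilon(y)}\prod_l|x_l|^2,
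\]
so $|F|^2e^{-2h_\varepsilon(y)}$ is integrable for the Haar measure of $T$. Let $x^\gamma$ occur in the Laurent series of $F$. By Parseval's identity, $\int_{\R^d}e^{2\gamma\cdot y-2h_\varepsilon(y)}\,{\rm d}y<\infty$, and this forces $\gamma\in Q_\varepsilon$. Letting $\varepsilon\to0$, we find a lattice point in $\xi+Q$.
\end{proof}

\subsection{A growth inequality} A minimizer with a larger center yields a quotient of $\Gamma$ in which the image of a finite set is controlled by the growth of $\Phi$.

\begin{lemma}\label{lem:growth}
Let $v\in\cV$ minimize $\cF$. There are $k\ge0$ and a surjective homomorphism $P:\Gamma\to\Z^k$ with the following properties.

\smallskip
\noindent{\rm(i)} $v(x^\gamma-1)>0$ for all $\gamma\in\ker P$.

\smallskip
\noindent{\rm(ii)} If $I$ is a set of indices with $\sum_{\tau\in I}c_\tau=1$, then every nonempty $B'\subset B_0$ satisfies
\[
\sum_{\tau\in I}c_\tau\log\frac{\Phi(B_\tau+B',v/\theta_\tau)}{\Phi(B_\tau,v/\theta_\tau)}\ \ge\ \log\frac{|P(B')|}{(m+1)^k}-k.
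\]
\end{lemma}

\begin{proof}
Let $Z$ be the center of $v$, and let $U$ be the space of $f\in V_{B_0}$ that vanish on $Z$. For $x\in Z$, the translate of $v$ with center $x^{-1}Z$ is again a minimizer in $\cV$. By Lemma \ref{lem:min} it agrees with $v$ on $V_{B_0}$. So $Z$ lies in the closed subgroup of translations that preserve $U$, and hence in the identity component $H$ of this subgroup, which is a subtorus. Let $k=\dim H$, and let $P$ be the restriction of characters to $H$. Then (i) holds. The elements of $U$ vanish at $\one$, and therefore on $H$. It follows that
\begin{equation}\label{eq:restr}
\dim\big(V_{B'}|_Z\big)=\dim\big(V_{B'}|_H\big)=|P(B')|.
\end{equation}

Let $k'=\dim Z\le k$. In the definition of $v$, let $z=(z_1,\dots,z_r)$ be the coordinates with positive weights $\alpha=(\alpha_1,\dots,\alpha_r)$. They locally define a subvariety $W\subset Y$ that dominates $Z$. Move the base point to a general point of $W$; this does not change $v$. At this point the Jacobian of $\pi$ is a unit times a monomial in $z$, and $W\to Z$ is a submersion onto the smooth part of $Z$. We can thus complete $z$ to coordinates $(z,t,\zeta)$, where $t_1,\dots,t_{k'}$ are pulled back from functions on $T$ that restrict to local coordinates on $Z$.

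Order the monomials $z^nt^\beta\zeta^\mu$ first by $\alpha\cdot n$, then by $|\beta|=\sum\beta_i$, and then lexicographically. This is a well-ordering compatible with multiplication. The initial exponent of $f\ne0$ is the least exponent that occurs in $f\circ\pi$. Let $E(B)$ be the set of initial exponents of elements of $V_B$. It has $|B|$ elements, and a basis with distinct initial exponents is adapted to $v$. Hence
\[
\Phi(B,v/\theta)=\sum_{(n,\beta,\mu)\in E(B)}e^{-\alpha\cdot n/\theta}.
\]
Let $b_\tau\ge0$ be the mean of $|\beta|$ over $E(B_\tau)$, with weights proportional to $e^{-\alpha\cdot n/\theta_\tau}$.

Let $v_\varepsilon$ be the valuation with weights $\alpha$ on $z$, $\varepsilon$ on each $t_i$, and $0$ on $\zeta$. Then $A(v_\varepsilon)=A(v)+\varepsilon k'$. If $f$ has initial exponent $(n,\beta,\mu)$, then $v_\varepsilon(f)=\alpha\cdot n+\varepsilon|\beta|$ for small $\varepsilon>0$. Using $\cF(v_\varepsilon)\ge\cF(v)$ and \eqref{eq:basis}, and differentiating at $\varepsilon=0$, we get
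\begin{equation}\label{eq:thin}
\sum_\tau c_\tau b_\tau\le mk'.
\end{equation}

The restriction to $W$ of the pullback of any $g\in\cO$ depends on $t$ alone. By \eqref{eq:restr}, $E(B')$ therefore contains $|P(B')|$ exponents of the form $(0,\beta',0)$. Initial exponents add under multiplication. So each pair $(n,\mu)$ that occurs in $E(B_\tau)$ occurs at least $|P(B')|$ times in $E(B_\tau+B')$. Since $\sum_\beta e^{-|\beta|/m}\le(m+1)^{k'}$, we obtain
\begin{align*}
\Phi(B_\tau+B',v/\theta_\tau)&\ge\frac{|P(B')|}{(m+1)^{k'}}\sum_{(n,\beta,\mu)\in E(B_\tau)}e^{-\alpha\cdot n/\theta_\tau}e^{-|\beta|/m}\\
&\ge\frac{|P(B')|}{(m+1)^{k'}}\,e^{-b_\tau/m}\,\Phi(B_\tau,v/\theta_\tau),
\end{align*}
the last step by Jensen's inequality. Now take logarithms, average over $I$, and use \eqref{eq:thin} and $k'\le k$.
\end{proof}

\section{Proof of Theorem \ref{thm:det}}\label{sec:main}

We shall prove the following alternative.

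\begin{proposition}\label{prop:main}
Let $\Gamma\subset\Q^d$ be a lattice. Either every cube of side $3$ meets $\Gamma$, or $\Gamma^*$ has a subgroup $M$ of rank $k\ge1$ with $\det M\le990^k$.
\end{proposition}

This implies Theorem \ref{thm:det}. Indeed, add to $\Lambda$ the integer span of an orthonormal basis of its orthogonal complement. The hypothesis is preserved, because the determinant of a subgroup is at least the determinant of its intersection with $\Lambda$ times that of its projection to the complement. So we may assume that $\Lambda$ has full rank. Choose matrices $g_n$ tending to the identity such that $1000g_n\Lambda\subset\Q^d$. For large $n$, the proposition shows that the dual of $1000g_n\Lambda$ meets every cube of side $3$. Now let $n\to\infty$ and rescale.

To prove the proposition we use about $\log d$ groups of terms in \eqref{eq:F}, at widely separated scales. Each group acts, in effect, on the quotient left by the preceding ones. Giving every group its own cube would lose a factor $\log d$. Instead, the groups choose their side lengths subject to common prices.

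\subsection{Preliminaries} Fix an integer $J\ge1$ with $3^J>d$, and put
\[
R=2^{J+2},\qquad h=\frac1{30dR},\qquad\cA=\{h,2h,\dots,R\}^d.
\]
Let $m$ be a large integer with $mh\Z^d\subset\Gamma$. For a vector $a$ whose entries are positive multiples of $h$, put
\[
Q(a)=\prod_i[0,a_i),\qquad B(a)=\Gamma\cap mQ(a),\qquad a^\flat_i=h\Big\lceil\frac{a_i}{4h}\Big\rceil.
\]
Then $B(a)+B(b)\subset B(a+b)$, and $a_i\le4a_i^\flat\le a_i+3h$. We take $B_0=B(2R,\dots,2R)$ and $c_0=1/(2R)$.

Let $\mathcal S$ be the compact convex set of tuples $\sigma=(\sigma_1,\dots,\sigma_J)$ of probability measures on $\cA$. Given $\theta_1,\dots,\theta_j\in(0,1]$ and $\sigma\in\mathcal S$, let $v_{j,\sigma}\in\cV$ be a minimizer of
\[
\cF_{j,\sigma}(v)=mA(v)+c_0\log\Phi(B_0,v)+\sum_{l=1}^j\sum_{a\in\cA}\sigma_l(a)\,\theta_l\log\Phi\big(B(a),v/\theta_l\big).
\]
For $a$ with entries at most $2R$, put
\[
\omega_{j,\sigma}(a)=\log\Phi\big(B(a),v_{j,\sigma}/\theta_j\big).
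\]
The minima are at most $(J+1)\log|B_0|$. By Lemma \ref{lem:min}, the values of $v_{j,\sigma}$ on $V_{B_0}$ and the numbers $\omega_{j,\sigma}(a)$ are continuous in $\sigma$. Lemma \ref{lem:growth} attaches to $v_{j,\sigma}$ a surjection $P:\Gamma\to\Z^k$ such that
\begin{equation}\label{eq:gain}
\sum_a\sigma_j(a)\big\{\omega_{j,\sigma}(a+b)-\omega_{j,\sigma}(a)\big\}\ge\log\frac{|P(B(b))|}{(m+1)^k}-k\qquad(b\in\cA).
\end{equation}

\begin{lemma}\label{lem:finite}
For large $m$, the kernels of these maps $P$ belong to a finite list that depends only on $\Gamma$ and $h$.
\end{lemma}

\begin{proof}
Take $b=(h,\dots,h)$. By \eqref{eq:cover} the left side of \eqref{eq:gain} is at most $d\log2$, so $|P(B(b))|\le2^de^k(m+1)^k$. Fix a basis $\gamma_1,\dots,\gamma_d$ of $\Gamma$. The set $B(b)$ contains a translate of $\{\sum n_i\gamma_i:0\le n_i<N\}$, with $N\ge cm$ and $c=c(\Gamma,h)>0$.

Suppose that $k$ of the vectors $P\gamma_i$ generate a subgroup of finite index $\Delta$ in $\Z^k$. The remaining ones generate the quotient. Adjoining them one at a time, we see that their combinations with coefficients in $[0,N)$ meet at least $\min(N,\Delta)$ cosets. Hence $|P(B(b))|\ge N^k\min(N,\Delta)$. For large $m$ this bounds $\Delta$ independently of $m$. Thus all $k\times k$ minors of the integer matrix $(P\gamma_i)$ are bounded, and these minors determine $\ker P$.
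\end{proof}

Choose one map $P$ for each kernel in the list, and extend it linearly to $\R^d$. For fixed $P$ of rank $k\ge1$ and fixed $a$ we have
\[
|P(B(a))|\sim m^k\vol_k(PQ(a))\qquad(m\to\infty).
\]
Indeed, $P(B(a))$ is contained in $\Z^k\cap mPQ(a)$. It contains every integer point whose fiber meets $mQ(a)$ farther than a fixed distance from the boundary. We now fix $m$ so large that, for all listed $P$ with $k\ge1$ and all $a,b\in\cA$,
\begin{gather}
|P(B(b))|\ge e^{-1/10}(m+1)^k\vol_k(PQ(b)),\label{eq:m1}\\
|P(B(a+a^\flat))|<(5^k+1)\,|P(B(a^\flat))|.\label{eq:m2}
\end{gather}
We also require that every listed kernel have a basis in $B_0-B_0$. The ideal $I_P=(x^\gamma-1:\gamma\in\ker P)$ is then generated by finitely many elements of $V_{B_0}$.

\subsection{Choice of the scales} For $\sigma\in\mathcal S$ put
\[
\bar a^{(j)}=\sum_a\sigma_j(a)\,a,\qquad\ell(\sigma)=\sum_{j=1}^J\bar a^{(j)}\in\R^d.
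\]

\begin{lemma}\label{lem:scales}
The numbers $\theta_1,\dots,\theta_J$ can be chosen so that the following holds. For every $\sigma\in\mathcal S$ there are surjections $P_j:\Gamma\to\Z^{k_j}$, $1\le j\le J$, such that, with $k_0=d$:

\smallskip
\noindent{\rm(a)} If $k_j=0$, every box with sides $1+\ell_i(\sigma)$ meets $\Gamma$.

\smallskip
\noindent{\rm(b)} If $k_j\ge1$, then for all $b\in\cA$,
\[
\sum_a\sigma_j(a)\big\{\omega_{j,\sigma}(a+b)-\omega_{j,\sigma}(a)\big\}\ge\log\vol_{k_j}(P_jQ(b))-k_j-\tfrac15.
\]

\noindent{\rm(c)} If $k_{j-1}\ge1$, then $\omega_{j,\sigma}(a)-\omega_{j,\sigma}(2a^\flat)\le k_{j-1}\log6$ for all $a\in\cA$.
\end{lemma}

\begin{proof}
Put $\theta_1=1$. Part (c) for $j=1$ follows from \eqref{eq:cover}, since $2^d$ translates of $B(2a^\flat)$ cover $B(a)$.

Suppose that $\theta_1,\dots,\theta_j$ have been chosen. For $\sigma^0\in\mathcal S$, let $P$ be the map attached to $v_{j,\sigma^0}$. By \eqref{eq:gain}, \eqref{eq:m1} and continuity, (b) holds with $P_j=P$ for all $\sigma$ in a neighborhood of $\sigma^0$. By Lemma \ref{lem:growth}(i), we may shrink the neighborhood so that $v_{j,\sigma}(I_P)$ has a positive lower bound on it. Finitely many of these neighborhoods cover $\mathcal S$. We thus obtain one number $\varepsilon>0$, and for each $\sigma$ a listed map $P_j$, such that (b) holds and
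\[
v_{j,\sigma}(I_{P_j})\ge2\varepsilon.
\]
If $k_j=0$, the center of $v_{j,\sigma}$ is $\{\one\}$, and Lemma \ref{lem:point} gives (a).

Now let $j<J$. We have $0\le\cF_{j+1,\sigma}-\cF_{j,\sigma}\le\theta_{j+1}\log|B_0|$. By Lemma \ref{lem:min} we can choose $\theta_{j+1}$ so small that, for all $\sigma$,
\[
v_{j+1,\sigma}(I_{P_j})\ge\varepsilon\ge\theta_{j+1}\log|B_0|.
\]
It remains to check (c) for $j+1$. Write $P=P_j$, $k=k_j\ge1$ and $v=v_{j+1,\sigma}/\theta_{j+1}$. Take a maximal set $X\subset P(B(a))$ whose translates of $P(B(a^\flat))$ are disjoint. Then $|X|\le5^k$ by \eqref{eq:m2}, and
\[
P(B(a))\subset X+P\big(B(a^\flat)-B(a^\flat)\big)\subset X-P(ma^\flat)+P(B(2a^\flat)).
\]
For $t<\log|B_0|$, the class of $x^\gamma$ modulo $\{f:v(f)>t\}$ depends only on $P\gamma$. So $r_t(B(a),v)\le5^kr_t(B(2a^\flat),v)$ for these $t$. The remaining $t$ contribute at most $1$ to $\Phi(B(a),v)$. Hence
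\[
\Phi(B(a),v)\le(5^k+1)\,\Phi(B(2a^\flat),v)\le6^k\,\Phi(B(2a^\flat),v).\qedhere
\]
\end{proof}

\subsection{The equilibrium} Let $\rho:[0,\infty)\to[1,R]$ be continuous, with $\rho=1$ on $[0,1]$ and $\rho=R$ on $[2,\infty)$. Define prices $p_i(\sigma)=\rho(\ell_i(\sigma))$. The functions
\begin{equation}\label{eq:payoff}
a\mapsto2^j\omega_{j,\sigma}(a)-p(\sigma)\cdot a\qquad(a\in\cA)
\end{equation}
depend continuously on $\sigma$. By Kakutani's fixed point theorem there is $\sigma\in\mathcal S$ such that each $\sigma_j$ is supported on the maximizers of \eqref{eq:payoff}. We fix this $\sigma$ and omit it from the notation. Note that
\begin{equation}\label{eq:price}
h\sum_ip_i\le\tfrac1{30},\qquad p_i\le1+p_i\ell_i.
\end{equation}

Let $a$ be in the support of $\sigma_j$. Replacing a single entry $a_i$ by $h\lceil a_i/(2h)\rceil\le(a_i+h)/2$ lowers $\omega_j$ by at most $\log2$, by \eqref{eq:cover}. Since $a$ is a maximizer, $p_i(a_i-h)/2\le2^j\log2$. Hence
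\begin{equation}\label{eq:single}
p_ia_i\le\tfrac32\,2^j.
\end{equation}
Averaging and summing over $j$ gives $p_i\ell_i<3\cdot2^J<R$. By the choice of $\rho$, this forces $\ell_i<2$ for all $i$. If some $k_j$ vanishes, Lemma \ref{lem:scales}(a) now gives the first alternative of Proposition \ref{prop:main}.

Assume from now on that all $k_j\ge1$. Comparing $a$ with $2a^\flat\in\cA$ and using Lemma \ref{lem:scales}(c), we find $\frac12\sum_ip_i(a_i-3h)\le2^jk_{j-1}\log6$. Thus $p\cdot a\le4\cdot2^jk_{j-1}$. The numbers $D^{(j)}_i=2^{-j}p_i\bar a_i^{(j)}$ therefore satisfy
\begin{equation}\label{eq:D}
0\le D_i^{(j)}\le\tfrac32,\qquad\sum_iD_i^{(j)}\le4k_{j-1}.
\end{equation}

\subsection{Estimate of the determinant} Choose $j\in\{0,\dots,J\}$ to maximize $3^jk_j$. Since $3^Jk_J>d=k_0$, we have $j\ge1$. Put $k=k_j$, $P=P_j$ and $q_i=2^{-j}p_i$. Then
\begin{equation}\label{eq:ranks}
k_l\le3^{j-l}k\qquad(0\le l\le J).
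\end{equation}

For $S\subset\{1,\dots,d\}$ with $|S|=k$, let $P_S$ be the corresponding square submatrix of the $k\times d$ matrix $P$. Let $b_i$ be $1/q_i$ rounded up to a multiple of $h$ if $i\in S$, and let $b_i=h$ otherwise. By \eqref{eq:single} and $p_i\ge1$, we have $a+b\in\cA$ for all $a$ in the support of $\sigma_j$. For these $a$, maximality gives
\[
\omega_j(a+b)-\omega_j(a)\le q\cdot b\le k+\tfrac1{10}.
\]
On the other hand, $\vol_k(PQ(b))\ge|\det P_S|\prod_{i\in S}b_i$. So Lemma \ref{lem:scales}(b) yields
\begin{equation}\label{eq:minor}
|\det P_S|\le e^{2k+3/10}\prod_{i\in S}q_i\le10^k\prod_{i\in S}q_i.
\end{equation}

Put $D^{(0)}=(1,\dots,1)$. By \eqref{eq:price} we have $q_i\le X_i+Y_i$, where
\[
X=\sum_{l=0}^j2^{l-j}D^{(l)},\qquad Y=\sum_{l=j+1}^J2^{l-j}D^{(l)}.
\]
We estimate $X$ in $\ell^2$ and $Y$ in $\ell^1$. By \eqref{eq:D} and \eqref{eq:ranks} we have $|D^{(l)}|_2^2\le18\cdot3^{j-l}k$ for all $l\ge0$. Hence
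\[
|X|_2\le\sqrt{18k}\,\sum_{n\ge0}\Big(\frac{\sqrt3}2\Big)^n\le32\sqrt k,\qquad|Y|_1\le12k\sum_{n\ge1}\Big(\frac23\Big)^n=24k.
\]
Using $1+(x+y)^2\le(1+x^2)(1+y)^2\le e^{x^2+2y}$ for $x,y\ge0$, we get
\[
\sum_{|S|=k}\prod_{i\in S}q_i^2\le48^{2k}\prod_{i=1}^d\Big(1+\frac{q_i^2}{48^2}\Big)\le48^{2k}e^{13k/9}\le99^{2k}.
\]
The rows of $P$ generate a subgroup $M\subset\Gamma^*$ of rank $k$. By the Cauchy--Binet formula and \eqref{eq:minor},
\[
(\det M)^2=\sum_{|S|=k}(\det P_S)^2\le990^{2k}.
\]
This proves Proposition \ref{prop:main}, and with it Theorem \ref{thm:det}.

\section{Proofs of Theorems \ref{thm:box} and \ref{thm:kron}}

\subsection{Preliminaries} We need a well-known consequence of Vaaler's cube slicing inequality \cite{V2}. That inequality states that every $k$-dimensional central section of $(-1,1)^d$ has volume at least $2^k$.

\begin{lemma}\label{lem:vaaler}
If a discrete subgroup $\Lambda\subset\R^d$ has no nonzero point in $(-L,L)^d$, then $\det M\ge L^{\rank M}$ for every subgroup $M\subset\Lambda$.
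\end{lemma}

\begin{proof}
Let $k=\rank M$. The section of the cube by the span of $M$ has volume at least $(2L)^k$. By Minkowski's theorem its volume is at most $2^k\det M$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:box}} After a diagonal change of variables we may assume that all $\delta_i=1$. Let $I=\prod[\alpha_i,\alpha_i+L_i]$. By Lemma \ref{lem:vaaler} and Theorem \ref{thm:det}, the cube $[0,3000]^d$ contains a measurable fundamental domain $\Omega$ for $\Gamma$. Then $(\Gamma\cap I)+\Omega$ contains $\prod[\alpha_i+3000,\alpha_i+L_i]$. Comparing volumes gives the lower bound.

For the upper bound, let $M_i$ be Selberg's majorant of $[\alpha_i,\alpha_i+L_i]$. It has integral $L_i+1$, and its Fourier transform vanishes outside $(-1,1)$ \cite{V}. Now apply Poisson summation over $\Gamma$ to $\prod M_i(y_i)$.

\subsection{Proof of Theorem \ref{thm:kron}} The discrete group $\{(-m\cdot\lambda,m):m\in\Z^N\}\subset\R^{N+1}$ has no nonzero point in
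\[
(-\delta,\delta)\times\prod_j(-1500/\epsilon_j,\,1500/\epsilon_j).
\]
Rescale the axes and apply Lemma \ref{lem:vaaler} and Theorem \ref{thm:det}. Every box with sides $3000/\delta,2\epsilon_1,\dots,2\epsilon_N$ then contains a point $(t,y)$ with $m\cdot(y-t\lambda)\in\Z$ for all $m\in\Z^N$. This means that $y_j\equiv\lambda_jt\pmod1$ for all $j$. Take the product of the given interval with the intervals $[\alpha_j-\epsilon_j,\alpha_j+\epsilon_j]$.

\section{Proofs of Theorem \ref{thm:sidon} and Corollary \ref{cor:bohr}}\label{sec:sidon}

\subsection{Preliminaries} For a finite set $S\subset G$ let
\[
\Lambda_S=\Big\{w\in\Z^S:\ \sum_{g\in S}w_g\,g=0\Big\}
\]
be its group of relations. Fix $L$. We call $S$ \emph{good} if $\det M\ge L^{\rank M}$ for every subgroup $M\subset\Lambda_S$. Subsets of good sets are good. An infinite set is good if all its finite subsets are. A \emph{circuit} is a minimal finite set that is not good.

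\begin{lemma}\label{lem:good}
A good set is $(1500/L)$-Kronecker.
\end{lemma}

\begin{proof}
Let $S$ be finite and good. By Theorem \ref{thm:det} applied to $L^{-1}\Lambda_S$, every cube of side $3000/L$ in $\R^S$ contains a point $y$ with $w\cdot y\in\Z$ for all $w\in\Lambda_S$. The map $g\mapsto y_g\bmod1$ then defines a homomorphism on the group generated by $S$, and this extends to $G$. The infinite case follows from the compactness of $\widehat G$.
\end{proof}

From now on $G$ is torsion-free, $L\ge3000$, and $E\subset G\setminus\{0\}$ satisfies \eqref{eq:pisier}. The next lemma shows that a set can obstruct only a proportional number of elements.

\begin{lemma}\label{lem:span}
Let $F\subset E$ be finite. At most $8\,\delta^{-1}(L\log L)\,|F|$ elements $g\in E$ belong to a circuit $C$ with $C\setminus\{g\}\subset F$.
\end{lemma}

\begin{proof}
Singletons in $E$ are good, so we may assume that $t=|F|\ge1$. Choose a subgroup $N\subset\Lambda_F$ that minimizes $L^{-2\rank N}\det N$. Comparison with $\{0\}$ gives $\det N\le L^{2t}$. Since $G$ is torsion-free, $\Z^F\cap\R N\subset\Lambda_F$, so minimality gives $N=\Z^F\cap\R N$. Let $\Pi$ be the orthogonal projection of $\R^F$ onto $N^\perp$.

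Let $g\notin F$ belong to a circuit $C$ with $C\setminus\{g\}\subset F$. We claim that there is a relation
\begin{equation}\label{eq:rel}
n_g\,g=\sum_{f\in F}c_{g,f}\,f,\qquad1\le n_g<L,\quad c_g\in\Z^F,\quad|\Pi c_g|_2<L.
\end{equation}
Take $M\subset\Lambda_C$ of rank $k$ with $\det M<L^k$. Since $C\setminus\{g\}$ is good, the subgroup $M_0=\{w\in M:w_g=0\}$ has rank $k-1$, and $\det M_0\ge L^{k-1}$. Let the vector with entry $n_g\ge1$ at $g$ and entries $-c_g$ on $F$ generate $M$ modulo $M_0$. Then
\[
\det M=\det M_0\cdot\big(n_g^2+\operatorname{dist}(c_g,\R M_0)^2\big)^{1/2}.
\]
Hence $n_g<L$, $\operatorname{dist}(c_g,\R M_0)<L$ and $\det M_0<L^k$. It remains to see that $M_0\subset\R N$. Otherwise $j=\rank(N+M_0)-\rank N\ge1$, and $N\cap M_0$ has rank $k-1-j$. The standard submodular inequality for determinants, together with the goodness of $C\setminus\{g\}$, gives
\[
\frac{\det(N+M_0)}{\det N}\le\frac{\det M_0}{\det(N\cap M_0)}<\frac{L^k}{L^{k-1-j}}\le L^{2j}.
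\]
This contradicts the choice of $N$, and proves \eqref{eq:rel}.

Let $U$ be any finite nonempty set of such elements $g$. By \eqref{eq:pisier} it has a quasi-independent subset $U'$, of size $u\ge\delta|U|/L$, on which $n_g$ has a constant value $n$. The $2^u$ points $\sum_{g\in U'}\varepsilon_g\Pi c_g$, with $\varepsilon_g=\pm1$, are distinct. Indeed, a coincidence would give $\sum(\varepsilon_g-\varepsilon'_g)c_g\in N$, and so $n\sum(\varepsilon_g-\varepsilon'_g)g=0$. This is impossible for a quasi-independent set in a torsion-free group. The mean square norm of these points is at most $uL^2$, so at least half of them have norm at most $L\sqrt{2u}$.

The points lie in the lattice $\Pi\Z^F$. This lattice has rank at most $t$, determinant $1/\det N\ge L^{-2t}$, and covering radius at most $\sqrt t/2$. So $2^{u-1}$ of its Voronoi cells lie in a ball of radius $\varrho$, where $\varrho^2=4L^2u+t/2$. Comparison with the integral of $e^{-\pi|y|^2/(64L^2)}$ shows that this ball has volume at most $(8L)^te^{\pi\varrho^2/(64L^2)}$. Therefore
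\[
2^{u-1}L^{-2t}\le(8L)^t\exp\Big(\frac{\pi u}{16}+\frac{\pi t}{128L^2}\Big).
\]
As $L\ge3000$, this gives $u\le7t\log L$, and so $|U|\le7\,\delta^{-1}tL\log L$. Adding the $t$ elements of $F$ completes the proof.
\end{proof}

\subsection{A lemma on transversals} The next lemma is due to Haxell \cite{Ha} for graphs. Aharoni and Berger \cite{AB} obtained versions for simplicial complexes by topological methods. We include a direct proof.

Let $X_1,\dots,X_n$ be disjoint finite sets, and let a family of nonempty subsets of their union, called edges, be given. A transversal of some of the $X_i$ consists of one element from each of them. It is \emph{free} if it contains no edge. A set $D$ \emph{dominates} $x$ if some edge $e\ni x$ satisfies $e\setminus\{x\}\subset D$.

\begin{lemma}\label{lem:trans}
Suppose that $X_2,\dots,X_n$ have a free transversal and that $X_1,\dots,X_n$ do not. Then there are an index set $I\ni1$ and a set $D$ with $|D|\le2(|I|-1)$ that dominates every element of $\bigcup_{i\in I}X_i$.
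\end{lemma}

\begin{proof}
We use induction on $n$. Deleting edges, we may assume that the family of edges is minimal subject to the hypothesis. If $\{x\}$ is an edge for every $x\in X_1$, take $I=\{1\}$ and $D=\emptyset$. This covers the case $n=1$.

Otherwise, choose $x\in X_1$ such that $\{x\}$ is not an edge, and add it to a free transversal of $X_2,\dots,X_n$. This produces an edge $e\ni x$ with $|e|\ge2$. By minimality, some transversal $T$ of all the $X_i$ contains $e$ and no other edge. Let $I_0\ni1$ be the set of indices met by $e$, so that $|I_0|=|e|$.

Form a new system. Its first class is $X_*=\bigcup_{i\in I_0}X_i\setminus e$, and its other classes are the $X_i$ with $i\notin I_0$. Its edges are the sets $f\setminus e$ for the edges $f\ne e$; these are nonempty because $f\not\subset T$. The set $T\setminus e$ is a free transversal of the classes other than $X_*$. Suppose that the whole new system had a free transversal $T'$, with its element of $X_*$ in $X_i$. Then $T'\cup(e\setminus X_i)$ would be a free transversal of the old system, which is impossible.

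The induction hypothesis now gives $I'\ni*$ and $D'$ for the new system. Put $I=(I'\setminus\{*\})\cup I_0$ and $D=D'\cup e$. Then $D$ dominates every element of $\bigcup_{i\in I}X_i$, and
\[
|D|\le2(|I'|-1)+|e|\le2(|I'|+|e|-2)=2(|I|-1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:sidon}} Let $r=\lceil16\,\delta^{-1}L\log L\rceil$. By Lemma \ref{lem:good} it suffices to partition $E$ into $r$ good sets. By compactness it is enough to do this for every finite subset of $E$.

Suppose that $E_0\subset E$ is a minimal finite set with no such partition. Apply Lemma \ref{lem:trans} to the classes $\{g\}\times\{1,\dots,r\}$, for $g\in E_0$. As edges take the sets $C\times\{s\}$, where $C\subset E_0$ is a circuit and $1\le s\le r$. Free transversals then correspond to partitions into good sets. We obtain a nonempty $I\subset E_0$ and a set $D$ with $|D|<2|I|$ that dominates every element of $I\times\{1,\dots,r\}$.

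For some $s$, the set $F=\{g:(g,s)\in D\}$ has fewer than $2|I|/r$ elements. Every $g\in I$ belongs to a circuit $C$ with $C\setminus\{g\}\subset F$. By Lemma \ref{lem:span},
\[
|I|\le8\,\delta^{-1}(L\log L)\,|F|<|I|.
\]
This contradiction proves the theorem.

\subsection{Proof of Corollary \ref{cor:bohr}} For (i), take $\epsilon=1/20$ in Theorem \ref{thm:sidon}. On an $\epsilon$-Kronecker set, every unimodular function is within $\frac13$ of a character $e(\xi(\cdot))$. Every function bounded by $1$ is the mean of two unimodular functions. By iteration, every bounded function on such a set is the restriction of an absolutely convergent series of characters. So the set is an $I_0$ set, and so is $\{0\}$.

For (ii), fix $g_0\in G$ and apply Theorem \ref{thm:sidon} to the Sidon set $E-g_0$ with $\epsilon=\frac14$. Approximating the constant function $\frac12$ on each class, we obtain $\xi_1,\dots,\xi_r\in\widehat G$ such that
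\[
\max_s\|\xi_s(g-g_0)\|\ge\tfrac14\qquad\text{for all }g\in E\setminus\{g_0\}.
\]
Thus an open neighborhood of $g_0$ in the Bohr compactification meets $E$ at most in $g_0$. The compactification is an infinite compact group, so it has no isolated points. Hence $E$ is not dense in it.

\end{document}
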